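\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathpazo}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathcal T}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\PR}{PR}
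\DeclareMathOperator{\GR}{GR}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\op}{op}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\title{Adaptive scaling: constant-factor approximation algorithms for partition rank and the codimension of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scaling algorithms compute tensor parameters that are governed by moment polytopes, such as the quantum functionals and the $G$-stable rank, and hence approximate the slice rank. They detect structure that is described by linear subspaces. From order four on, the basic measures of structure of a tensor are the \emph{partition rank} and the \emph{geometric rank}. These depend on nonlinear equations, and the slice rank can exceed them by an unbounded factor.

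We show that geodesically convex optimization reaches these parameters as well, provided that the scaling of each tensor factor may depend on random vectors inserted into the earlier factors. Our results are as follows.
\begin{itemize}
\item We define the \emph{adaptive potential} of a tensor by a nested minimization, and prove that each level is a geodesically convex problem that can be solved in polynomial time.
\item For every fixed order, we approximate the partition rank and the geometric rank within a constant factor in randomized polynomial time.
\item Given homogeneous polynomials of degree at most a constant $k$, in any number of variables, we approximate the \emph{codimension of their zero set} within a factor $k(2^k-1)$ in randomized polynomial time. Achieving a factor $k-1-\eps$ is NP-hard for $k\ge3$.
\item We approximate the strength of a form of fixed degree within a constant factor.
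\end{itemize}
The inputs have Gaussian rational coefficients, and running times refer to the Turing model.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Many algebraic parameters that appear to require elimination theory can be computed by convex optimization on the positive definite matrices. Operator scaling computes the non-commutative rank~\cite{GGOW20}, and non-commutative optimization extends this method to general group actions~\cite{BFGOWW19}. Recently, Do\u{g}an, Sakabe and Walter~\cite{DSW26} developed a mirror descent method for moment polytopes. It computes the quantum functionals~\cite{CVZ23} and Derksen's $G$-stable rank~\cite{Der22} to inverse-polynomial accuracy in polynomially many iterations. As a result, the slice rank of a tensor of fixed order, which is NP-hard to compute~\cite{BILPS21}, can be approximated within a constant factor.

For tensors of order at least four, the slice rank is only a crude measure of structure. Let us view a tensor of order $k+1$ as a $k$-linear map $T\colon(\CC^n)^k\to\CC^m$. The following parameters are the ones that matter in additive combinatorics, commutative algebra and the circle method.
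\begin{itemize}
\item The \emph{partition rank} $\PR(T)$~\cite{Nas20} is the least number of terms in an expression of $T$ as a sum of products of two multilinear maps in disjoint sets of variables. Its counterpart for polynomials is the \emph{strength}~\cite{Sch85,AH20}.
\item The \emph{geometric rank} $\GR(T)$~\cite{KMZ23} is the codimension of the variety $\{T(x_1,\dots,x_k)=0\}$. Its counterpart for polynomials is the codimension of the singular locus~\cite{Bir62}.
\end{itemize}
These two ranks agree up to a factor depending only on the order~\cite{CM23}. However, their definitions involve a search over nonlinear decompositions or the dimension of a variety, and computing dimensions is NP-hard~\cite{Koi97}. To our knowledge, no polynomial-time algorithm was known that approximates either rank within a constant factor for any order $\ge4$.

We give such an algorithm for every fixed order. It also applies to a problem in which tensors do not appear: it approximates the codimension of an arbitrary projective variety defined by equations of bounded degree.

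\subsection{Motivation: letting the scaling depend on the input}\label{sub:motivation}

Consider the tensor of order four given by
\begin{equation}\label{eq:example}
 T(x_1,x_2,x_3)=(x_1^\top x_2)\,x_3 .
\end{equation}
Its partition rank is one. On the other hand, all its marginals are uniform, so its slice rank and its singleton quantum functionals are equal to $n$, the largest possible value. Scaling the factors by fixed matrices reveals nothing about it. One can weight larger bipartitions, as in the noncrossing quantum functionals~\cite{CVZ23,BCFLN26}, which are now known to be spectral points~\cite{VZ26}. But those functionals describe large Kronecker powers of $T$, and each of them uses only mutually compatible bipartitions. A partition rank decomposition may use all bipartitions at once.

The structure of~\eqref{eq:example} becomes linear as soon as $x_1$ is fixed: the map then vanishes when $x_2$ lies in a hyperplane, which depends on $x_1$. This suggests the following procedure. We draw $x_1,\dots,x_k$ one after another from centered Gaussian distributions, and we choose each covariance matrix \emph{after} seeing the earlier vectors. We try to make $T(x_1,\dots,x_k)$ small, and we pay the relative entropy of each distribution with respect to the standard Gaussian. Shrinking one direction by a factor $\tau$ costs about $2\log\tau$. Thus, the optimal cost for $\tau T$ counts, roughly, how many equations have to be imposed to make $T$ vanish.

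\subsection{Framework and general results: the adaptive potential}\label{sub:framework}

Let $\xi$ be a standard complex Gaussian vector in $\CC^n$. For $g\in\GL(n)$, the relative entropy of $g\xi$ with respect to $\xi$ is
\[
 c(g)\coloneqq\tr g^\dagger g-\log\det g^\dagger g-n .
\]
We write $T(x)$ for the $(k-1)$-linear map obtained by inserting $x$ as the first argument. The \emph{adaptive potential} is defined recursively by $A_0(w)\coloneqq\norm w^2$ for $w\in\CC^m$, and
\begin{equation}\label{eq:intro-A}
 A_k(T)\coloneqq\inf_{g\in\GL(n)}\Bigl\{c(g)+\EE\,A_{k-1}\bigl(T(g\xi)\bigr)\Bigr\}.
\end{equation}
The expectation in~\eqref{eq:intro-A} takes the place of the Kempf--Ness function. It is not the logarithm of a norm, because it contains the optimal values of a continuum of further minimization problems. Nevertheless, it is geodesically convex. The reason is that $A_k$ is \emph{plurisubharmonic}. This property implies geodesic convexity at the next level, and it survives the minimization over $g$.

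\begin{theorem}[Convexity and computation, see Corollary~\ref{cor:convex} and Theorem~\ref{thm:compute}]\label{thm:intro-compute}
The objective in~\eqref{eq:intro-A} is a geodesically convex function of $gg^\dagger\in\PD(n)$. For fixed $k$, a randomized algorithm computes $A_k(T)$ to additive error $\delta$ in time polynomial in the bit-length of $T$ and in $1/\delta$.
\end{theorem}

Multiplying $T$ by an exponentially large number $\tau$ increases its bit-length only polynomially. We show that at this scale the potential measures the rank.

\begin{theorem}[Growth of the potential, see Propositions~\ref{prop:upper} and~\ref{prop:lower}]\label{thm:intro-growth}
Let $T$ have Gaussian integer entries, let $\ell\ge1$ be an integer, and put $\tau\coloneqq2kn\ell\cdot2^{k\ell}$. Then
\[
 2\GR(T)\,\ell\log2-kn\log(6k)\ \le\ A_k(\tau T)\ \le\ 2\PR(T)\log\tau+n\log(1+\norm T^2).
\]
\end{theorem}

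The point is that both error terms are polynomial in the input length. They do not involve the coefficients of an optimal decomposition, over which we have no control. In the upper bound these coefficients are eliminated by convexity. In the lower bound we avoid them by comparing a Gaussian integral with a count of lattice points.

Several ingredients are classical. Formula~\eqref{eq:intro-A} is the Gibbs variational principle restricted to Gaussian distributions. The preservation of plurisubharmonicity is an instance of the minimum principle of Kiselman~\cite{Kis78} and Loeb~\cite{Loe85}; we include a short proof. Comparisons between volumes and integer zeros of multilinear maps go back to the work of Birch and Schmidt on the circle method~\cite{Bir62,Sch85}. Klartag~\cite{Kla18} used adaptively chosen Gaussian increments to keep a random point on a complex variety. What is new here is the potential~\eqref{eq:intro-A}, its efficient computation, and the approximation algorithms that result from it.

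\subsection{Applications}\label{sub:intro-applications}

\subsubsection{Partition rank and geometric rank}

\begin{theorem}[Tensor ranks, see Theorem~\ref{thm:ranks}]\label{thm:intro-ranks}
Fix $k$. There is a randomized polynomial-time algorithm that, given a tensor $T$ of order $k+1$ with Gaussian rational entries, outputs with high probability an integer $R$ such that
\[
 \GR(T)\le R\le k\PR(T).
\]
Consequently, it approximates both $\PR(T)$ and $\GR(T)$ within a factor $k(2^k-1)$.
\end{theorem}

The last sentence uses the inequality $\PR(T)\le(2^k-1)\GR(T)$ of Cohen and Moshkovitz~\cite{CM23}. For order three, partition rank and slice rank coincide, and a constant-factor approximation is already provided by the $G$-stable rank~\cite{Der22,DSW26}.

\subsubsection{Codimension of varieties}

\begin{theorem}[Codimension, see Theorem~\ref{thm:codim}]\label{thm:intro-codim}
Fix $k$. There is a randomized polynomial-time algorithm that, given homogeneous polynomials $F_1,\dots,F_m\in\QQ(\ii)[x_1,\dots,x_n]$ of degrees between $1$ and $k$, outputs with high probability an integer $R$ such that
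\[
 h\le R\le k(2^k-1)\,h,\qquad\text{where } h\coloneqq\codim\{x\in\CC^n\mid F_1(x)=\dots=F_m(x)=0\}.
\]
\end{theorem}

There is no assumption on the number of equations, on the size of $h$, or on the variety, which may be reducible and singular. For squarefree monomials, $h$ is the vertex cover number of a hypergraph with edges of size at most $k$. Thus, Theorem~\ref{thm:intro-codim} extends the constant-factor approximability of that problem from monomial ideals to all homogeneous ideals. The same special case shows that the factor has to grow at least linearly with $k$ (Remark~\ref{rem:hardness}). Applied to the partial derivatives of a form, the theorem approximates its strength (Corollary~\ref{cor:strength}).

Our results have the following limitations. The algorithm is randomized, and the exponent of its running time depends on $k$. It estimates the ranks but does not output a decomposition. It relies on complex analysis and does not apply in positive characteristic. Finally, it does not settle whether convex optimization on moment polytopes is possible with a polylogarithmic dependence on the accuracy.

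\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the required facts from algebra, probability and complex analysis. In Section~\ref{sec:potential} we establish the convexity properties of the adaptive potential, and in Section~\ref{sec:growth} we bound its growth. Section~\ref{sec:algorithm} gives the algorithm, including its bit complexity. Section~\ref{sec:applications} derives the applications. Appendix~\ref{app:proofs} proves two known algebraic lemmas in the form in which we use them.

\section{Preliminaries}\label{sec:prelim}

We write $[k]\coloneqq\{1,\dots,k\}$ and use natural logarithms. The symbol $\norm\cdot$ denotes the Euclidean norm of the array of entries of a vector, matrix or tensor, and $\norm\cdot_{\op}$ is the operator norm. Inputs are given by listing all entries or coefficients in binary.

\subsection{Tensors, forms and their ranks}\label{sub:ranks}

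Let $\TT_k$ be the space of $k$-linear maps $(\CC^n)^k\to\CC^m$, with $\TT_0\coloneqq\CC^m$. Every tensor of order $k+1$ can be put in this form by padding with zeros, which does not change the ranks below. For $T\in\TT_k$ and $x\in\CC^n$, the contraction $T(x)\in\TT_{k-1}$ satisfies $\norm{T(x)}\le\norm T\norm x$.

The \emph{partition rank} $\PR(T)$ is the least $r$ for which
\begin{equation}\label{eq:decomposition}
 T(x_1,\dots,x_k)=\sum_{i=1}^r f_i(x_{S_i})\,U_i(x_{[k]\setminus S_i}).
\end{equation}
Here $\emptyset\ne S_i\subseteq[k]$, we write $x_S\coloneqq(x_j)_{j\in S}$, each $f_i$ is a multilinear form, and each $U_i$ is a multilinear map to $\CC^m$ (a constant if $S_i=[k]$). The coefficients may be arbitrary complex numbers. The \emph{geometric rank} $\GR(T)$ is the codimension of $Z(T)\coloneqq\{T=0\}\subseteq\CC^{kn}$. The common zero set of the $f_i$ is a cone contained in $Z(T)$, and $T$ can be expanded in the coordinates of $x_1$. Hence
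\begin{equation}\label{eq:trivial}
 \GR(T)\le\PR(T)\le n .
\end{equation}

Let $F\colon\CC^n\to\CC^m$ be a homogeneous polynomial map of degree $k\ge1$. Its \emph{polarization} $T_F\in\TT_k$ is the coefficient of $s_1\cdots s_k$ in $F(s_1x_1+\dots+s_kx_k)$. It satisfies $T_F(x,\dots,x)=k!\,F(x)$. The following lemma contains the comparisons of~\cite{CM23,BL24} over $\CC$.

\begin{lemma}\label{lem:taylor}
Let $F$ be as above, and let $h$ be the codimension of its zero set.
\begin{enumerate}[(a)]
\item We have $F=\sum_{i\in[h]}\sum_{j\in[k]}q_{ij}U_{ij}$, where $q_{ij}$ is a form of degree $j$ and $U_{ij}$ is a homogeneous polynomial map of degree $k-j$.
\item We have $h\le\GR(T_F)$ and $\PR(T_F)\le(2^k-1)h$.
\item Every $T\in\TT_k$ satisfies $\PR(T)\le(2^k-1)\GR(T)$.
\end{enumerate}
\end{lemma}

We also use a standard form of the Schwartz--Zippel lemma for varieties.

\begin{lemma}\label{lem:sz}
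Let $Z\subseteq\CC^N$ be the zero set of polynomials of degree at most $k$, and let $h$ be its codimension. Let $z$ be a random vector with independent discrete coordinates, none of which takes any value with probability larger than $a\le1$. Then $\Pr[z\in Z]\le k^Na^h$.
\end{lemma}

\noindent Both lemmas are proved in Appendix~\ref{app:proofs}.

\subsection{Complex Gaussians}\label{sub:gaussians}

Throughout, $\xi,\xi_1,\xi_2,\dots$ are independent random vectors in $\CC^n$ with density $\pi^{-n}e^{-\norm\xi^2}$. The distribution of $g\xi$ depends only on the covariance $gg^\dagger$. Its relative entropy with respect to $\xi$ is
\begin{equation}\label{eq:cost}
 c(g)=\sum_{a=1}^n(\sigma_a-1-\log\sigma_a)\ge0,
\end{equation}
where $\sigma_1,\dots,\sigma_n$ are the eigenvalues of $gg^\dagger$. Jensen's inequality gives the Gibbs inequality: for every measurable $\varphi\ge0$,
\begin{equation}\label{eq:gibbs}
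 c(g)+\EE\,\varphi(g\xi)\ge-\log\EE\,e^{-\varphi(\xi)} .
\end{equation}
For $T\in\TT_k$ we have $\EE\norm{T(g\xi)}^2\le\norm g_{\op}^2\norm T^2$, with equality for $g=I$. If $X$ is Hermitian, then $Y_X\coloneqq\xi^\dagger X\xi-\tr X$ satisfies
\begin{equation}\label{eq:moments}
 \EE\,Y_X^2=\norm X^2,\qquad \EE\,Y_X^4\le9\norm X^4 .
\end{equation}
This follows by diagonalizing $X$, since the $\abs{\xi^{(a)}}^2$, for the coordinates $\xi^{(a)}$ of $\xi$, are independent exponential variables with variance $1$ and fourth central moment $9$.

\subsection{Plurisubharmonic functions}\label{sub:psh}

A continuous real function on an open subset of $\CC^N$ is \emph{plurisubharmonic} if its value at the center of any complex-affine disc in its domain is at most its average over the boundary circle. This property is preserved by averages and by composition with holomorphic maps. A subharmonic function on $\CC$ that depends only on the real part of its argument is convex.

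The set $\PD(n)$ of positive definite matrices is a Hadamard manifold whose geodesics are the curves $s\mapsto ge^{2sX}g^\dagger$, with $g\in\GL(n)$ and $X$ Hermitian. We need one result on matrix-valued functions.

\begin{theorem}[Matrix Fej\'er--Riesz theorem, \cite{Ros68,DR10}]\label{thm:FR}
Let $\Sigma(\zeta)$ be a matrix-valued trigonometric polynomial that is positive definite for all $\abs\zeta=1$. Then there is a matrix-valued polynomial $g(z)$, invertible for all $\abs z\le1$, such that $\Sigma(\zeta)=g(\zeta)g(\zeta)^\dagger$ for $\abs\zeta=1$.
\end{theorem}

\section{The adaptive potential}\label{sec:potential}

In this section we show that the recursion~\eqref{eq:intro-A} preserves plurisubharmonicity, and we deduce that every level is geodesically convex.

\begin{definition}[Adaptive potential]\label{def:A}
Put $A_0(w)\coloneqq\norm w^2$ for $w\in\TT_0$. For $k\ge1$, $T\in\TT_k$ and $g\in\GL(n)$, put
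\[
 \Psi_k(T,g)\coloneqq c(g)+\EE\,A_{k-1}\bigl(T(g\xi)\bigr),\qquad A_k(T)\coloneqq\inf_{g\in\GL(n)}\Psi_k(T,g).
\]
\end{definition}

\begin{proposition}\label{prop:basic}
For every $k\ge0$, the following hold.
\begin{enumerate}[(a)]
\item $0\le A_k(T)\le\norm T^2$, and $A_k(e^{\ii\theta}T)=A_k(T)$ for $\theta\in\RR$.
\item $\abs{\sqrt{A_k(T)}-\sqrt{A_k(T')}}\le\norm{T-T'}$.
\item $A_k$ is plurisubharmonic on $\TT_k$.
\end{enumerate}
For $k\ge1$, the function $\Psi_k$ is continuous and plurisubharmonic on $\TT_k\times\GL(n)$, and it depends on $g$ only through $gg^\dagger$.
\end{proposition}

\begin{proof}
The claims are clear for $k=0$. Suppose that (a)--(c) hold for $k-1$. Then $\Psi_k$ is finite and continuous by dominated convergence. The function $c(g)=\norm g^2-\log\abs{\det g}^2-n$ is plurisubharmonic, and so is $(T,g)\mapsto A_{k-1}(T(g\xi))$ for each fixed $\xi$. This proves the assertions about $\Psi_k$.

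(a) For the upper bound take $g=I$. The other statements are inherited from $A_{k-1}$.

(b) We first show that the infimum can be restricted to $\norm g_{\op}\le1$. Given $g$, choose $g'$ such that $g'g'^\dagger$ is obtained from $gg^\dagger$ by lowering all eigenvalues larger than one to one. Then $c(g')\le c(g)$ by~\eqref{eq:cost}. Moreover, $g\xi$ has the distribution of $g'\xi+y$, where $y$ is an independent centered complex Gaussian. The distribution of $y$ is invariant under multiplication by $e^{\ii\theta}$. Hence the plurisubharmonicity of $A_{k-1}$ gives
\[
 A_{k-1}\bigl(T(g'\xi)\bigr)\le\EE_y\,A_{k-1}\bigl(T(g'\xi+y)\bigr),
\]
and so $\Psi_k(T,g')\le\Psi_k(T,g)$.

Now let $\norm g_{\op}\le1$ and $D\coloneqq T'-T$. The induction hypothesis and the triangle inequality in $\RR\oplus L^2$ give
\[
 \sqrt{\Psi_k(T',g)}\le\Bigl(c(g)+\EE\bigl(\sqrt{A_{k-1}(T(g\xi))}+\norm{D(g\xi)}\bigr)^2\Bigr)^{1/2}\le\sqrt{\Psi_k(T,g)}+\norm D .
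\]
Take the infimum over $g$, and then exchange the roles of $T$ and $T'$.

(c) By (b), $A_k$ is continuous. Fix a disc $T_z\coloneqq T_0+zT_1$, $\abs z\le1$, and $\eps>0$. We write $\oint$ for the average over the unit circle. For every point of the circle there is a $g$ such that $\Psi_k(T_\zeta,g)<A_k(T_\zeta)+\eps$ on an arc around that point. By compactness, there is a step function $\Sigma_0$ from the circle to $\PD(n)$ with
\[
 \Psi_k\bigl(T_\zeta,\Sigma_0(\zeta)^{1/2}\bigr)<A_k(T_\zeta)+\eps\qquad(\abs\zeta=1).
\]
The Fej\'er means of $\Sigma_0$ are trigonometric polynomials. They take values in the convex hull of the finitely many values of $\Sigma_0$, which is a compact subset of $\PD(n)$, and they converge to $\Sigma_0$ outside a finite set. By bounded convergence, one of them, say $\Sigma$, satisfies
\[
 \oint\Psi_k\bigl(T_\zeta,\Sigma(\zeta)^{1/2}\bigr)\le\oint A_k(T_\zeta)+2\eps .
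\]
Factor $\Sigma=gg^\dagger$ as in Theorem~\ref{thm:FR}. Then $z\mapsto\Psi_k(T_z,g(z))$ is subharmonic near the closed unit disc. Therefore
\[
 A_k(T_0)\le\Psi_k(T_0,g(0))\le\oint\Psi_k(T_\zeta,g(\zeta))\le\oint A_k(T_\zeta)+2\eps .
\]
Since $\eps$ was arbitrary, the claim follows.
\end{proof}

\begin{corollary}[Convexity]\label{cor:convex}
Let $k\ge1$ and $T\in\TT_k$.
\begin{enumerate}[(a)]
\item The function $s\mapsto\Psi_k(T,ge^{sX})$ is convex on $\RR$ for all $g\in\GL(n)$ and Hermitian $X$. That is, $\Psi_k(T,\cdot)$ defines a geodesically convex function on $\PD(n)$.
\item The function $s\mapsto A_k(e^sT)$ is convex on $\RR$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:basic}, the functions $z\mapsto\Psi_k(T,ge^{zX})$ and $z\mapsto A_k(e^zT)$ are subharmonic on $\CC$ and independent of the imaginary part of $z$.
\end{proof}

The innermost minimization has a closed form, which shows that the potential grows only logarithmically.

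\begin{lemma}\label{lem:log}
For a matrix $M\in\TT_1$ we have $A_1(M)=\log\det(I+M^\dagger M)$. For all $k\ge1$ and $T\in\TT_k$,
\begin{equation}\label{eq:logbound}
 A_k(T)\le\Psi_k(T,I)\le n\log(1+\norm T^2)\quad(k\ge2),\qquad A_1(M)\le n\log(1+\norm M^2).
\end{equation}
\end{lemma}

\begin{proof}
Put $H\coloneqq I+M^\dagger M$. Then $\Psi_1(M,g)=c(H^{1/2}g)+\log\det H$, whose minimum is $\log\det H\le n\log(1+\norm M^2)$. For $k\ge2$, induction and Jensen's inequality give $\Psi_k(T,I)\le\EE\,n\log(1+\norm{T(\xi)}^2)\le n\log(1+\norm T^2)$.
\end{proof}

\section{Growth of the potential}\label{sec:growth}

We now prove the two bounds of Theorem~\ref{thm:intro-growth}.

\subsection{Upper bound by the partition rank}

\begin{proposition}\label{prop:upper}
For all $k\ge1$, $T\in\TT_k$ and $\tau\ge1$,
\[
 A_k(\tau T)\le2\PR(T)\log\tau+n\log(1+\norm T^2).
\]
\end{proposition}

\begin{proof}
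Fix a decomposition~\eqref{eq:decomposition} with $r=\PR(T)$ terms. Let $I_j$ be the set of indices $i$ with $\max S_i=j$. We define random vectors $x_1,\dots,x_k$ in this order. Once $x_1,\dots,x_{j-1}$ are known, each $f_i$ with $i\in I_j$ is a linear form in $x_j$. Let $P_j$ be the orthogonal projection onto the orthogonal complement of the common kernel of these linear forms. It has rank at most $\abs{I_j}$ and depends measurably on $x_1,\dots,x_{j-1}$. Put
\[
 g_j\coloneqq(I-P_j)+\tau^{-1}P_j,\qquad x_j\coloneqq g_j\xi_j .
\]
Using these matrices as candidates in the successive infima of Definition~\ref{def:A}, we obtain
\begin{equation}\label{eq:strategy}
 A_k(\tau T)\le\sum_{j=1}^k\EE\,c(g_j)+\tau^2\,\EE\norm{T(x_1,\dots,x_k)}^2 .
\end{equation}
By~\eqref{eq:cost}, $c(g_j)\le2\abs{I_j}\log\tau$, so the sum is at most $2r\log\tau$. For $i\in I_j$, the value $f_i(x_{S_i})$ is $\tau^{-1}$ times the value obtained by replacing $x_j$ with $\xi_j$. Since $\norm{x_l}\le\norm{\xi_l}$ for all $l$, it follows that
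\[
 \tau\norm{T(x_1,\dots,x_k)}\le\Bigl(\sum_{i=1}^r\norm{f_i}\norm{U_i}\Bigr)\prod_{l=1}^k\norm{\xi_l}.
\]
Hence the last term of~\eqref{eq:strategy} is bounded by a constant $C$, which depends on the decomposition but not on $\tau$.

It remains to remove this constant. By Corollary~\ref{cor:convex}(b), the function $u(s)\coloneqq A_k(e^sT)-2rs$ is convex. We have just seen that it is bounded above on $[0,\infty)$, so it is nonincreasing there. Thus $u(\log\tau)\le u(0)=A_k(T)$, and Lemma~\ref{lem:log} completes the proof.
\end{proof}

\subsection{Lower bound by the geometric rank}

For the lower bound, we first drop the restriction to Gaussian distributions.

\begin{lemma}\label{lem:integral}
For all $k\ge0$ and $T\in\TT_k$, we have $e^{-A_k(T)}\le\EE\exp\bigl(-\norm{T(\xi_1,\dots,\xi_k)}^2\bigr)$.
\end{lemma}

\begin{proof}
For $k=0$ this is an equality. For $k\ge1$, inequality~\eqref{eq:gibbs} gives $e^{-A_k(T)}\le\EE\,e^{-A_{k-1}(T(\xi_1))}$, and we conclude by induction.
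\end{proof}

\begin{proposition}\label{prop:lower}
Let $k\ge1$, and let $T\in\TT_k$ have entries in $\ZZ[\ii]$. Put $N\coloneqq kn$, let $\ell\ge1$ be an integer, and put $\tau\coloneqq2N\ell\cdot2^{k\ell}$. Then
\[
 A_k(\tau T)\ge2\GR(T)\,\ell\log2-N\log(6k).
\]
\end{proposition}

\begin{proof}
Write $h\coloneqq\GR(T)$, $B\coloneqq2^\ell$ and $\lambda\coloneqq(2N\ell)^2$, so that $\tau^2=\lambda B^{2k}$. For a positive definite quadratic form $Q$ on $\CC^p=\RR^{2p}$, Poisson summation gives
\begin{equation}\label{eq:poisson}
 \int_{\CC^p}e^{-Q(x)}\,\mathrm dx\le\sum_{z\in\ZZ[\ii]^p}e^{-Q(z)},
\end{equation}
because the Fourier transform of $e^{-Q}$ is positive. Now consider
\[
 W(x_1,\dots,x_k)\coloneqq\exp\Bigl(-B^{-2}\sum_{j=1}^k\norm{x_j}^2-\lambda\norm{T(x_1,\dots,x_k)}^2\Bigr).
\]
Since $T$ is multilinear, $W$ is a positive multiple of a centered Gaussian in each $x_j$ when the other arguments are fixed. Applying~\eqref{eq:poisson} to one argument at a time, we find
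\begin{equation}\label{eq:sum-integral}
 (\pi B^2)^N\,\EE\exp\bigl(-\tau^2\norm{T(\xi_1,\dots,\xi_k)}^2\bigr)=\int_{\CC^N}W\le\sum_{z\in\ZZ[\ii]^N}W(z).
\end{equation}

Let $\Theta\coloneqq\sum_{t\in\ZZ[\ii]}e^{-\abs t^2/B^2}$. By~\eqref{eq:poisson} and an integral comparison,
\[
 \pi B^2\le\Theta\le(1+\sqrt\pi B)^2\le3\pi B^2 .
\]
Let $z\in\ZZ[\ii]^N$ be random, with independent coordinates that take the value $t$ with probability $e^{-\abs t^2/B^2}/\Theta$. These probabilities are at most $B^{-2}$. The right-hand side of~\eqref{eq:sum-integral} equals $\Theta^N\,\EE\,e^{-\lambda\norm{T(z)}^2}$. By integrality, either $T(z)=0$ or $\norm{T(z)}\ge1$. Lemma~\ref{lem:sz} therefore yields
\[
 \EE\,e^{-\lambda\norm{T(z)}^2}\le k^NB^{-2h}+e^{-\lambda}\le2k^NB^{-2h},
\]
where we used $\lambda\ge2N\log B\ge2h\log B$. Together with Lemma~\ref{lem:integral} and~\eqref{eq:sum-integral}, this gives
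\[
 e^{-A_k(\tau T)}\le3^N\cdot2k^NB^{-2h}\le(6k)^NB^{-2h}. \qedhere
\]
\end{proof}

\section{Computing the potential}\label{sec:algorithm}

We compute $A_k$ by Riemannian gradient descent, calling the algorithm for $A_{k-1}$ at random points. The gradient can be expressed through \emph{values} of $A_{k-1}$, so we never have to differentiate an inner minimization.

In Sections~\ref{sub:estimates} and~\ref{sub:descent} we fix $k\ge2$, a tensor $T\in\TT_k$, and an integer $\Lambda\ge\max\{n,\,n\log(1+\norm T^2)\}$. We abbreviate
\[
 \varphi(x)\coloneqq A_{k-1}(T(x)),\qquad\psi(g)\coloneqq\Psi_k(T,g),\qquad\mathcal S\coloneqq\{g\in\GL(n)\mid\psi(g)\le\Lambda\}.
\]
Note that $I\in\mathcal S$ by Lemma~\ref{lem:log}.

\subsection{Gradient, smoothness and diameter}\label{sub:estimates}

Define the Hermitian matrix
\begin{equation}\label{eq:gradient}
 G(g)\coloneqq g^\dagger g-I+\EE\bigl[\varphi(g\xi)\,(\xi\xi^\dagger-I)\bigr].
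\end{equation}

\begin{lemma}\label{lem:estimates}
Let $L\coloneqq108\Lambda^2$ and $g\in\mathcal S$. Then:
\begin{enumerate}[(a)]
\item $\norm g_{\op}^2\le4\Lambda$, $\ (\EE\,\varphi(g\xi)^4)^{1/4}\le8\Lambda^2$, and $\norm{G(g)}\le12\Lambda^2$.
\item $\psi(ge^X)\le\psi(g)+2\tr(G(g)X)+L\norm X^2$ for all Hermitian $X$ with $\norm X\le1$.
\item $\psi(g)-A_k(T)\le4\Lambda^2\norm{G(g)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\varphi\ge0$, we have $c(g)\le\Lambda$. By~\eqref{eq:cost} and $\log\sigma\le\sigma/2$, every eigenvalue $\sigma$ of $gg^\dagger$ satisfies
\begin{equation}\label{eq:eigenvalues}
 e^{-\Lambda-1}\le\sigma\le2\Lambda+2\le\min\{4\Lambda,\,e^{\Lambda+1}\}.
\end{equation}
For any matrix $g'$ with $\norm{g'}_{\op}^2\le30\Lambda$, Lemma~\ref{lem:log} and $\log(1+u)\le\sqrt u$ give
\[
 \varphi(g'\xi)\le n\log\bigl(1+30\Lambda\norm T^2\norm\xi^2\bigr)\le\Lambda+n\sqrt{30\Lambda}\,\norm\xi .
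\]
As $\EE\norm\xi^4=n(n+1)\le2n^2$ and $n\le\Lambda$, we obtain
\begin{equation}\label{eq:phi4}
 \bigl(\EE\,\varphi(g'\xi)^4\bigr)^{1/4}\le8\Lambda^2 .
\end{equation}
By~\eqref{eq:moments} and the Cauchy--Schwarz inequality, $\EE[\varphi(g\xi)Y_X]\le8\Lambda^2\norm X$ for Hermitian $X$. Thus the expectation in~\eqref{eq:gradient} has norm at most $8\Lambda^2$. Also $\norm{g^\dagger g-I}\le4\Lambda\sqrt n\le4\Lambda^2$.

(b) The density of $e^{sX}\xi$ relative to that of $\xi$ is
\[
 p_s(\xi)=\exp\bigl(-2s\tr X+\xi^\dagger(I-e^{-2sX})\xi\bigr).
\]
Its first two derivatives at $s=0$ are $2Y_X$ and $4Y_X^2-4\xi^\dagger X^2\xi$. For any $g'\in\GL(n)$ we have $\psi(g'e^{sX})=c(g'e^{sX})+\EE[\varphi(g'\xi)p_s(\xi)]$. Since $\varphi$ grows logarithmically, we may differentiate under the expectation. This gives
\begin{align}
 \frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\psi(g'e^{sX})&=2\tr(G(g')X),\label{eq:first}\\
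 \frac{\mathrm d^2}{\mathrm ds^2}\Big|_{s=0}\psi(g'e^{sX})&=4\tr(g'^\dagger g'X^2)+4\,\EE\bigl[\varphi(g'\xi)(Y_X^2-\xi^\dagger X^2\xi)\bigr].\notag
\end{align}
Take $g'=ge^{tX}$ with $t\in[0,1]$. Then $\norm{g'}_{\op}^2\le4e^2\Lambda\le30\Lambda$. By $\varphi\ge0$, \eqref{eq:moments} and~\eqref{eq:phi4}, the second derivative is at most $(120\Lambda+96\Lambda^2)\norm X^2\le2L\norm X^2$. The claim follows from Taylor's theorem.

(c) By~\eqref{eq:eigenvalues}, $\mathcal S$ is compact, so $\psi$ has a minimizer $g_\star\in\mathcal S$. Let $X$ be the Hermitian matrix with $ge^{2X}g^\dagger=g_\star g_\star^\dagger$. Applying~\eqref{eq:eigenvalues} to $g$ and $g_\star$ gives $\norm X_{\op}\le\Lambda+1$, hence $\norm X\le2\Lambda^2$. By Corollary~\ref{cor:convex}(a) and~\eqref{eq:first},
\[
 A_k(T)=\psi(ge^X)\ge\psi(g)+2\tr(G(g)X)\ge\psi(g)-4\Lambda^2\norm{G(g)}. \qedhere
\]
\end{proof}

\subsection{The descent}\label{sub:descent}

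Let $\delta\in(0,1)$, and put $\gamma\coloneqq\delta/(16\Lambda^2)$ and $\eta\coloneqq1/(16L)$. Starting from $g\coloneqq I$, \emph{adaptive scaling} repeats the following steps.
\begin{enumerate}[(1)]
\item Obtain a Hermitian matrix $\widehat G$ with $\norm{\widehat G-G(g)}\le\gamma/4$.
\item If $\norm{\widehat G}\le\gamma$, stop and return $g$.
\item Otherwise, replace $g$ by $g(I-\eta\widehat G)$.
\end{enumerate}

\begin{lemma}\label{lem:descent}
All iterates lie in $\mathcal S$. The algorithm stops after at most $\Lambda/(\eta\gamma^2)=O(\Lambda^7/\delta^2)$ updates, and its output satisfies $\psi(g)\le A_k(T)+\delta/2$.
\end{lemma}

\begin{proof}
Suppose that $g\in\mathcal S$ and $\norm{\widehat G}>\gamma$, and write $G\coloneqq G(g)$. By Lemma~\ref{lem:estimates}(a), $\eta\norm{\widehat G}\le1/2$. Hence $X\coloneqq\log(I-\eta\widehat G)$ satisfies
\[
 \norm{X+\eta\widehat G}\le\eta^2\norm{\widehat G}^2,\qquad\norm X\le2\eta\norm{\widehat G}\le1 .
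\]
Moreover, $\tr(G\widehat G)\ge\frac34\norm{\widehat G}^2$ and $2\norm G\le L$. Lemma~\ref{lem:estimates}(b) now gives
\[
 \psi\bigl(g(I-\eta\widehat G)\bigr)-\psi(g)\le\bigl(-\tfrac32\eta+L\eta^2+4L\eta^2\bigr)\norm{\widehat G}^2\le-\eta\gamma^2 .
\]
Thus the iterates stay in $\mathcal S$, and the bound on their number follows from $0\le\psi\le\Lambda$. At termination $\norm G\le5\gamma/4$, so Lemma~\ref{lem:estimates}(c) gives $\psi(g)-A_k(T)\le5\Lambda^2\gamma\le\delta/2$.
\end{proof}

\subsection{Sampling and bit complexity}

\begin{theorem}[Computing the adaptive potential]\label{thm:compute}
Fix $k\ge1$. There is a randomized algorithm that takes $T\in\TT_k$ with Gaussian rational entries and rationals $\delta,\beta\in(0,1)$, and outputs a rational number that is within $\delta$ of $A_k(T)$ with probability at least $1-\beta$. Its running time is polynomial in the input length and in $1/\delta$.
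\end{theorem}

\begin{proof}
We use induction on $k$. For $k=1$, compute $\det(I+T^\dagger T)$ exactly and approximate its logarithm (Lemma~\ref{lem:log}). Let $k\ge2$. We may choose $\Lambda$ polynomially bounded in the input length. Below, ``polynomial'' means polynomial in the input length, which includes $\log(1/\beta)$, and in $1/\delta$.

We run the descent of Section~\ref{sub:descent} and then estimate $\psi(g)=c(g)+\EE\,\varphi(g\xi)$ to accuracy $\delta/2$. By Lemma~\ref{lem:descent}, the result is within $\delta$ of $A_k(T)$. All that is needed are polynomially many expectations
\[
 \EE\bigl[\varphi(g\xi)\,w(\xi)\bigr],\qquad g\in\mathcal S,
\]
where $w$ is the constant $1$, or the real or imaginary part of an entry of $\xi\xi^\dagger-I$. Put $\delta_1\coloneqq\gamma/(20n)$. We allow every randomized step a failure probability of $\beta$ divided by a sufficiently large polynomial, so that a union bound applies.

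\emph{Sampling.} By Lemma~\ref{lem:estimates}(a) and the Cauchy--Schwarz inequality, $\varphi(g\xi)w(\xi)$ has second moment $O(\Lambda^4)$. Hence a median of means of polynomially many independent samples is within $\delta_1$ of its expectation, except with the allowed probability.

\emph{Evaluating a sample.} Except with the allowed probability, a sample $\xi$ has polynomially bounded norm, and we can generate from random bits a dyadic approximation $\tilde\xi$ with polynomially many correct bits. Proposition~\ref{prop:basic}(b) gives
\[
 \bigl\lvert\sqrt{\varphi(g\xi)}-\sqrt{\varphi(g\tilde\xi)}\bigr\rvert\le\norm T\,\norm g_{\op}\,\norm{\xi-\tilde\xi}.
\]
Here $\norm T\le e^{\Lambda/2}$ and $\norm g_{\op}^2\le4\Lambda$, and $\varphi$ and $w$ are polynomially bounded at both points. So polynomially many bits ensure that replacing $\xi$ by $\tilde\xi$ changes the sample value by at most $\delta_1/2$. The tensor $T(g\tilde\xi)$ has Gaussian rational entries, which we compute exactly. A recursive call with inverse-polynomial accuracy then evaluates $A_{k-1}(T(g\tilde\xi))\,w(\tilde\xi)$ to within $\delta_1/2$. Changing all samples by at most $\delta_1$ changes a median of means by at most $\delta_1$.

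\emph{Rounding.} We insert the estimates into~\eqref{eq:gradient} and round the result to a Hermitian matrix $\widehat G$ with entries on a fixed dyadic grid of spacing between $\delta_1/2$ and $\delta_1$. The real and imaginary parts of all entries are then correct to within $3\delta_1$. Hence $\norm{\widehat G-G(g)}\le3\sqrt2\,n\delta_1\le\gamma/4$, as required in step~(1). The matrix $g$ is a product of polynomially many factors $I-\eta\widehat G$ of bounded norm with a common denominator of polynomial bit-length. Its bit-length is therefore polynomial.

In total, we make polynomially many recursive calls, on inputs of polynomial length and with inverse-polynomial accuracy. Since $k$ is fixed, the running time is polynomial. We abort if this time bound is exceeded, which happens only if one of the randomized steps has failed.
\end{proof}

\section{Applications}\label{sec:applications}

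In this section, ``with high probability'' means with probability at least $1-\beta$, for any prescribed $\beta>0$, at a cost polynomial in $\log(1/\beta)$.

\subsection{Partition rank and geometric rank}

\begin{theorem}[Approximating tensor ranks]\label{thm:ranks}
Fix $k\ge1$. There is a randomized polynomial-time algorithm that, given $T\in\TT_k$ with Gaussian rational entries, outputs with high probability an integer $R$ with $\GR(T)\le R\le k\PR(T)$. In particular,
\[
 \GR(T)\le R\le k(2^k-1)\GR(T)\qquad\text{and}\qquad R/k\le\PR(T)\le(2^k-1)R .
\]
\end{theorem}

\begin{proof}
After clearing denominators, $T$ has Gaussian integer entries. Put $N\coloneqq kn$, and choose an integer $\ell\ge1$ with
\[
 \max\bigl\{N\log(6k),\ 2n\log(2N\ell)+n\log(1+\norm T^2)\bigr\}\le\tfrac14\,\ell\log2 .
\]
A sufficiently large constant multiple of $n\lceil\log(2n)+\log(1+\norm T^2)\rceil$ has this property, so $\ell$ is polynomial in the input length. Let $\tau\coloneqq2N\ell\cdot2^{k\ell}$. Propositions~\ref{prop:upper} and~\ref{prop:lower}, together with $\PR(T)\le n$, give
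\[
 \GR(T)-\frac18\le\frac{A_k(\tau T)}{2\ell\log2}\le k\PR(T)+\frac18 .
\]
The tensor $\tau T$ has polynomial bit-length. By Theorem~\ref{thm:compute}, we can compute the middle expression to within $1/4$. Let $R$ be the nearest integer to the result. Then $\GR(T)\le R\le k\PR(T)$, and the remaining inequalities follow from Lemma~\ref{lem:taylor}(c).
\end{proof}

\subsection{Codimension of varieties}

\begin{theorem}[Approximating codimension]\label{thm:codim}
Fix $k\ge1$. There is a randomized polynomial-time algorithm that, given forms $F_1,\dots,F_m\in\QQ(\ii)[x_1,\dots,x_n]$ of degrees in $[k]$, outputs with high probability an integer $R$ with $h\le R\le k(2^k-1)h$, where $h$ is the codimension of their common zero set in $\CC^n$.
\end{theorem}

\begin{proof}
Replace each form $F_i$ of degree $j<k$ by the $n$ forms $x_a^{k-j}F_i$, $a\in[n]$. This does not change the zero set, and it yields a homogeneous polynomial map $F$ of degree $k$. Its polarization $T_F$ is computable in polynomial time. Apply Theorem~\ref{thm:ranks} to $T_F$. By Lemma~\ref{lem:taylor}(b),
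\[
 h\le\GR(T_F)\le R\le k\PR(T_F)\le k(2^k-1)h . \qedhere
\]
\end{proof}

\begin{remark}[Hardness]\label{rem:hardness}
For a $k$-uniform hypergraph on $[n]$, consider the monomials $\prod_{a\in e}x_a$, where $e$ runs over the edges. Their zero set is the union of the coordinate subspaces $\{x_a=0\ \forall a\in C\}$ over all vertex covers $C$. So its codimension is the vertex cover number. For $k\ge3$ it is NP-hard to approximate this number within $k-1-\eps$~\cite{DGKR05}. Under the unique games conjecture, the same holds for $k-\eps$ and all $k\ge2$~\cite{KR08}.
\end{remark}

\begin{question}
Can the codimension be approximated in polynomial time within a factor that is polynomial in $k$?
\end{question}

\subsection{Strength}

The \emph{strength} $\str(f)$ of a form $f$ of degree $d\ge2$ is the least $r$ such that $f=\sum_{i=1}^rp_iq_i$ with complex forms $p_i,q_i$ of positive degree.

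\begin{corollary}[Approximating strength]\label{cor:strength}
Fix $d\ge2$ and put $k\coloneqq d-1$. For a form $f$ of degree $d$ with Gaussian rational coefficients, one can compute in randomized polynomial time an integer $R'$ such that, with high probability,
\[
 \str(f)\le R'\le2k^2(2^k-1)\str(f).
\]
\end{corollary}

\begin{proof}
Let $h$ be the codimension of $\{\nabla f=0\}$. If $f=\sum_{i=1}^rp_iq_i$, then $\nabla f$ vanishes wherever all $p_i$ and $q_i$ do, so $h\le2\str(f)$. Conversely, by Lemma~\ref{lem:taylor}(a), the partial derivatives of $f$ lie in an ideal generated by $kh$ forms of degrees in $[k]$. By Euler's identity so does $f$, hence $\str(f)\le kh$; this is the bound of~\cite{BL24}. Now apply Theorem~\ref{thm:codim} to the partial derivatives and output $R'\coloneqq kR$.
\end{proof}

\appendix
\section{Technical proofs}\label{app:proofs}

The first proof expands at a smooth point, following the approach of~\cite{CM23,BL24}.

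\begin{proof}[Proof of Lemma~\ref{lem:taylor}]
(a) Let $Z$ be the zero set of $F$, with its reduced structure. Choose a smooth point $x_0\in Z$ at which $Z$ has codimension $h$. There are holomorphic coordinates $q_1,\dots,q_n$ centered at $x_0$ in which $Z$ is locally given by $q_1=\dots=q_h=0$. As $F$ vanishes on this coordinate subspace, we have $F=\sum_{i=1}^hq_iU_i$ near $x_0$, with holomorphic maps $U_i$. Expand both sides at $x_0+y$ as power series in $y$, and compare the parts of degree $k$. On the left this part is $F(y)$. On the right it is $\sum_i\sum_{j=1}^kq_{ij}(y)U_{ij}(y)$, where $q_{ij}$ is the part of degree $j$ of $q_i$ and $U_{ij}$ is the part of degree $k-j$ of $U_i$. There is no term with $j=0$ because $q_i(x_0)=0$.

(b) Substitute $y=s_1x_1+\dots+s_kx_k$ in (a) and take the coefficient of $s_1\cdots s_k$. For each $i\in[h]$ and each nonempty $S\subseteq[k]$ we obtain one term, namely the polarization of $q_{i,\abs S}$ at $x_S$ times the polarization of $U_{i,\abs S}$ at $x_{[k]\setminus S}$. Hence $\PR(T_F)\le(2^k-1)h$.

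Next, $Z(T_F)$ is a cone of dimension $kn-\GR(T_F)$. Its intersection with the diagonal $\{x_1=\dots=x_k\}$, which is a linear subspace of codimension $(k-1)n$, therefore has dimension at least $n-\GR(T_F)$. This intersection is isomorphic to $Z$, so $h\le\GR(T_F)$.

(c) Regard $T$ as a homogeneous polynomial map $F$ of degree $k$ on $\CC^{kn}$. Its zero set has codimension $\GR(T)$. Restricting the $j$-th argument of $T_F$ to the $j$-th block of coordinates, for each $j$, gives back $T$. Restriction does not increase the partition rank, so the claim follows from (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sz}]
By the B\'ezout inequality~\cite[Prop.~2.3]{HS80}, the degrees of the irreducible components of $Z$ sum to at most $k^N$. It therefore suffices to show that every irreducible variety $Y\subseteq\CC^N$ satisfies
\[
 \Pr[z\in Y]\le\deg(Y)\,a^{\codim Y}.
\]
We use induction on $N$, the case $N=0$ being trivial. If the last coordinate is constant on $Y$, then $z_N$ takes this value with probability at most $a$, and $Y$ is a variety of codimension $\codim Y-1$ in $\CC^{N-1}$. Otherwise, every nonempty slice $Y\cap\{z_N=t\}$ has pure codimension $\codim Y$ in $\CC^{N-1}$, and the degrees of its components sum to at most $\deg Y$. In both cases the claim follows by conditioning on $z_N$ and applying the induction hypothesis.
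\end{proof}

\end{document}
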